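\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Lattice determinants with curved boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, up to $o(1)$, the logarithm of the determinant of the discrete Laplacian on the lattice points of a large planar domain with analytic boundary. This proves the Cardy--Peschel formula for the determinant in curved domains. The constant term contains the zeta-regularized determinant and a bounded oscillation, which is an explicit sum over the rational tangents of the boundary. We also treat corners of arbitrary angle, and show that the expansion fails for some $C^\infty$ domains. The oscillation is computed from a version of the half-space formula that Feldman and Smart used to find facets in a free boundary problem.
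\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

For a finite set $X\subseteq\Z^2$, let $Z(X)$ be the determinant of the discrete Dirichlet Laplacian: the matrix indexed by $X$ with $4$ on the diagonal, $-1$ at pairs of neighbors, and $0$ elsewhere. It counts spanning trees with wired boundary, and it determines the partition function of the Gaussian free field.

Cardy and Peschel \cite{CP} predicted that the free energy of a critical planar system of size $h$ contains a universal multiple of $\log h$, determined by the curvature and the corners of the boundary. For $\log Z$ this has been proved for polygons whose sides have rational slopes. To our knowledge it has remained open for every curved domain, including the disk.

The obstacle is arithmetic. The leading term of $\log Z(X)$ is proportional to the number of lattice points, and for a disk of radius $h$ the fluctuations of this number are at least of order $h^{1/2}$. Each boundary correction involves a further lattice point count. We show that all these counts have nearly the same error, so that they cancel up to a bounded term. We then compute that term.

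\subsection{The discrete problem}

Given a domain $\Omega\subseteq\R^2$, a scale $h\ge1$, and a shift $\xi\in\R^2$, we write throughout
\[
D=h\Omega+\xi\quad\mbox{and}\quad X=D\cap\Z^2 .
\]

\begin{definition}
A bounded connected open Lipschitz set $\Omega$ is \emph{admissible} if $\partial\Omega$ is a finite union of compact $C^\infty$ arcs, meeting only at their endpoints, on each of which the curvature does not change sign. It is \emph{regular} if, in addition, $\partial\Omega$ is $C^\infty$ and its curvature has finitely many zeros.
\end{definition}

Polygons are admissible, and bounded domains with real analytic boundary are regular. Neither convexity nor simple connectivity is assumed. We write $\nu$ for the outer normal, $\kappa$ for the curvature, and $\chi$ for the Euler characteristic. An endpoint $v$ of an arc is called a vertex. It has a tangent wedge $W_v$ of angle $\alpha_v\in(0,2\pi)$.

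Let $\zeta(s)=\sum_j\lambda_j^{-s}$, where $\lambda_j$ are the Dirichlet eigenvalues of $\Omega$. This function continues analytically to $s=0$, and $e^{-\zeta'(0)}$ is the zeta-regularized determinant. The value $\zeta(0)$ is the constant term in the small-time expansion of the heat trace, which is known \cite{NRS} to be
\begin{equation}\label{e.zetazero}
\zeta(0)=\frac1{12\pi}\int_{\partial\Omega}\kappa+\sum_v\frac{\pi^2-\alpha_v^2}{24\pi\alpha_v}.
\end{equation}
For a regular domain this equals $\chi/6$.

The lattice enters through the Fourier coefficients $\hat S:\Z^2\to\R$ of
\[
S(\theta)=\log(4-2\cos\theta_1-2\cos\theta_2).
\]
It is classical that $\hat S(0)=4G/\pi$, where $G$ is Catalan's constant. We define
\[
\sigma(\nu)=\frac14\sum_{q\in\Z^2}|q\cdot\nu|\,\hat S(q)^2 .
\]

\subsection{Main results}

We begin with the Cardy--Peschel formula.

\begin{theorem}\label{t.main}
If $\Omega$ is admissible, then, as $h\to\infty$ and uniformly in $\xi$,
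\begin{multline}\label{e.main}
\log Z(X)=\hat S(0)\,\#X+h\int_{\partial\Omega}\sigma(\nu)-2\zeta(0)\log h\\
-\zeta'(0)+\chi c_0+\sum_v c(W_v)+\Psi_h(\xi)+o(1).
\end{multline}
Here $c_0$ is the absolute constant \eqref{e.czero}, and $c(W)$ depends only on the wedge $W$ and vanishes for half-planes. The function $\Psi_h$ is $\Z^2$-periodic, has mean zero, and is bounded independently of $h$.
\end{theorem}

We next identify $\Psi_h$. For a primitive vector $p\in\Z^2$, let $p^\perp=(-p_2,p_1)$ and
\[
S_p(t)=\sum_{j\ne0}\hat S(jp^\perp)e^{ijt},\qquad E_p=\sum_{j\ge1}j\,\hat S(jp^\perp)^2 .
\]
Write $T_n(f)$ for the $n\times n$ Toeplitz matrix with symbol $f$, and put
\[
E_p^\pm(n)=\log\det T_n(e^{\pm S_p}),\qquad E_p^\pm(0)=0,\qquad E_p^\pm(\infty)=E_p .
\]
Let $\psi(y)=\lceil y\rceil-y-\frac12$ be the sawtooth function.

Suppose $\Omega$ is regular. A point $z\in\partial\Omega$ is a \emph{rational tangency} if $\nu(z)=p/|p|$ for a primitive $p$ and the restriction of $x\mapsto p\cdot x$ to $\partial\Omega$ has a local extremum at $z$. Its sign is $+$ at a maximum and $-$ at a minimum. Let $\tau_z=p\cdot(hz+\xi)$, and consider the set
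\[
\{p\cdot x=\lceil\tau_z\rceil-1\}\cap D\quad\mbox{(sign $+$)}\qquad\mbox{or}\qquad\{p\cdot x=\lceil\tau_z\rceil\}\setminus D\quad\mbox{(sign $-$)}.
\]
Let $n_z$ be the number of lattice points in the component of this set that meets the normal line at $hz+\xi$, and let $n_z=0$ if there is no such component. Thus $n_z$ is the length of the last row of $X$, or of its complement, at the tangency.

\begin{theorem}\label{t.oscillation}
The following hold as $h\to\infty$, uniformly in $\xi$.
\begin{enumerate}
\item[$(i)$] If $\Omega$ is regular, then
\begin{equation}\label{e.Psi}
\Psi_h(\xi)=\sum_z\Big(\pm E_p\,\psi(\tau_z)+E^\pm_p(n_z)-E_p\Big)+o(1),
\end{equation}
where $z$ runs over the rational tangencies, with normal $p$ and sign $\pm$. The series converges absolutely.
\item[$(ii)$] If $\Omega$ is a polygon, with arbitrary slopes, then
\[
\Psi_h(\xi)=\sum_v\Phi_{W_v}(hv+\xi)+o(1),
\]
where $\Phi_W$ is a bounded $\Z^2$-periodic function that depends only on $W$.
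\end{enumerate}
\end{theorem}

The sum \eqref{e.Psi} has no limit, even for the centered disk (Remark \ref{r.disk}). Theorem \ref{t.trees} gives the corresponding formula for spanning trees with free boundary. For admissible domains that are neither regular nor polygonal, we bound $\Psi_h$ but do not compute it.

Finally, the hypothesis on the sign of the curvature cannot be dropped.

\begin{theorem}\label{t.failure}
There is a bounded simply connected $C^\infty$ domain for which the oscillation in $\xi$ of $\log Z(X)-\hat S(0)\#X$ is at least $2^{k-5}$ when $h=3^k$ and $k\ge1$.
\end{theorem}

\subsection{Polygons and Szeg\H{o} theorems}

Duplantier--David \cite{DD} obtained the expansion for rectangles, and Kenyon \cite{Kenyon} for simply connected rectilinear polygons. Finski \cite{Finski} treated surfaces tiled by squares, and Izyurov--Khristoforov \cite{IK} surfaces tiled by squares or equilateral triangles. The result closest to ours is that of Greenblatt \cite{Greenblatt}, for integer dilates of polygons with integer vertices. In that case the terms $\Phi_{W_v}(hv)$ are constant. Some of these works allow other lattices, boundary conditions, or flat bundles, which we do not consider. In all of them the discrete boundary is periodic along each side.

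For symbols without zeros, two-term expansions in several dimensions go back to Widom \cite{Widom} in the continuum and to Linnik \cite{Linnik} and Doktorskii \cite{Doktorskii} on the lattice. Our $\sigma$ has the form found there. Expanding a determinant in loops and measuring the set of translates of each loop is the method of Kac \cite{Kac} and Widom. The curvature term in that measure was found by Roccaforte \cite{Roccaforte}, and Goldman \cite{Goldman} related the convex hull of the Brownian bridge to the heat trace. The description of $\zeta'(0)$ by Brownian loops is also known; see \cite{APPS}. Section \ref{s.scaling} builds on these ideas, which give the average of $\log Z(X)$ over $\xi$. Our main new step is to remove the average.

\subsection{The half-space formula}

Feldman and Smart \cite{FS} considered the discrete harmonic function of slope $p$ in a lattice half-space, and computed its Laplacian $H(p)$ at an extreme boundary point. In the plane, and with our normalization of $S$, their formula is
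\begin{equation}\label{e.FS}
H(p)^2=|p|^2\exp\Big(\sum_{q\in\Z^2:\ p\cdot q=0}\hat S(q)\Big).
\end{equation}
So a boundary point sees the direction of the boundary only through the integer relations that the direction satisfies. All irrational directions give the same value, and so do the limits of irrational half-planes, in which half of the top row is present. They used the jumps at rational directions to produce facets.

The determinant behaves similarly. As $\xi$ moves, lattice points cross $\partial D$. Almost every entering point sees a half-plane of the generic kind, and multiplies $Z$ by nearly $e^{\hat S(0)}$. Hence $\log Z(X)-\hat S(0)\#X$ changes appreciably only where a short row is being built at a rational tangency. The cost of such a row comes from a version of \eqref{e.FS} with a Fourier variable along the row. Identities of this type go back to Spitzer \cite{Spitzer} and Helson--Lowdenslager \cite{HL}, and we prove ours by Spitzer's cyclic shifts.

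\subsection{Outline}

Section \ref{s.halfplane} expands the determinant in loops and solves the half-plane problem. Section \ref{s.lattice} counts lattice points near the boundary, one loop at a time. Section \ref{s.scaling} computes the corresponding areas and proves Theorems \ref{t.main} and \ref{t.oscillation}. Section \ref{s.other} treats free boundary conditions and proves Theorem \ref{t.failure}. Constants $C,c>0$ may depend on $\Omega$ and may change from line to line.

\section{The Half-Plane Problem}\label{s.halfplane}

\subsection{Loops}

The letter $F$ always denotes a compact set containing the origin. We write
\[
r(F)=\max_{k\in F}|k|,\qquad s_F(\nu)=\max_{k\in F}k\cdot\nu,
\]
and, for any set $U$,
\[
U\ominus F=\{x:x+F\subseteq U\},\qquad \partial_FU=U\setminus(U\ominus F).
\]
We call $\partial_FU$ the boundary layer. If $F\subseteq\Z^2$, then $\partial_FX=\Z^2\cap\partial_FD$.

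Give each nearest-neighbor walk of length $n\ge1$ from $0$ to $0$ the weight $4^{-n}/n$. Let $\mu$ be the image of this measure under the map that sends a walk to its set of vertices $F$. Let $P$ be the transition matrix of simple random walk. Expanding the logarithm in the definition of $S$ gives
\begin{equation}\label{e.Shat}
\hat S(q)=1_{\{q=0\}}\log4-\sum_{n\ge1}\frac1nP^n(0,q).
\end{equation}
In particular, $\mu$ has total mass $\|\mu\|=\log4-\hat S(0)$. The Gaussian bound $P^n(0,q)\le Cn^{-1}e^{-c|q|^2/n}$ shows that $0<-\hat S(q)\le C|q|^{-2}$ for $q\neq0$. Hence the series for $\sigma$ and $S_p$ converge absolutely, and $\sum_pE_p<\infty$.

\begin{lemma}\label{l.loops}
For every finite $Y\subseteq\Z^2$,
\[
\log Z(Y)=\hat S(0)\,\#Y+\int\#\partial_FY\,d\mu(F).
\]
\end{lemma}

\begin{proof}
The restriction $P_Y$ of $P$ to $Y$ has spectral radius less than one. Thus
\[
\log Z(Y)=\#Y\log4-\sum_{n\ge1}\frac1n\tr P_Y^n=\#Y\log4-\int\#(Y\ominus F)\,d\mu .
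\]
Now use $\log 4=\hat S(0)+\|\mu\|$.
\end{proof}

The loops of length $2n$ have total weight
\begin{equation}\label{e.wn}
w_n=\frac1{2n}4^{-2n}\binom{2n}n^2=\frac1{2\pi n^2}+O(n^{-3}).
\end{equation}
Let $F_n$ be the vertex set of a uniformly chosen such loop, and let $\beta$ be the range of a standard planar Brownian bridge from $0$ to $0$ of duration one. Write $d_H$ for the Hausdorff distance. The strong approximation of Lawler--Trujillo Ferreras \cite[Section 3]{LTF} gives, for each $n$, a coupling in which $d_H(F_n,\sqrt n\beta)\le C\log(n+1)$ outside an event of probability $Cn^{-10}$. Since $r(F_n)\le n$ and $r(\beta)$ has Gaussian tails, it follows that
\begin{equation}\label{e.coupling}
\E\,d_H(F_n,\sqrt n\beta)^4\le C\log^4(n+1).
\end{equation}
In particular $\E\,r(F_n)^4\le Cn^2$, and so
\begin{equation}\label{e.moment}
\int r(F)\,d\mu<\infty .
\end{equation}

\subsection{Rational slopes}

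Fix a primitive $p\in\Z^2$. An \emph{excursion} is a walk of length $n\ge1$ that begins and ends on the line $\{p\cdot x=0\}$ and has all its other vertices in $\{p\cdot x<0\}$. Let $K(j)$ be the sum of $4^{-n}$ over the excursions from $0$ to $jp^\perp$. For finite $J\subseteq\Z$, let $K_J=(K(j-i))_{i,j\in J}$.

For finite $F\subseteq\Z^2$, the points of $F$ that maximize $p\cdot k$ form a translate of $\{jp^\perp:j\in F^p\}$ for a unique $F^p\subseteq\Z$ with $\min F^p=0$. We call $F^p$ the top row of $F$, and $\ell_p(F)=\max F^p$ its length.

At $t=0$, the right side of \eqref{e.symbol} below is the exponential in \eqref{e.FS}.

\begin{lemma}\label{l.factor}
We have $\sum_jK(j)<1$ and
\begin{equation}\label{e.symbol}
4\Big(1-\sum_{j\in\Z}K(j)e^{ijt}\Big)=\exp\Big(\sum_{j\in\Z}\hat S(jp^\perp)e^{ijt}\Big).
\end{equation}
Moreover, for every finite $J\subseteq\Z$,
\begin{equation}\label{e.trace}
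\int\#(J\ominus F^p)\,d\mu=-\log\det(I-K_J).
\end{equation}
\end{lemma}

\begin{proof}
Consider a walk $\gamma$ of length $n$ from $0$ to $jp^\perp$. Let $m$ be the number of times $0\le i<n$ at which $p\cdot\gamma_i$ is maximal. Cyclic shifts of the steps preserve $m$ and the endpoint. Exactly $m$ of the $n$ shifts stay in $\{p\cdot x\le0\}$, and each of these is a concatenation of $m$ excursions. Therefore, for every shift-invariant $\varphi\ge0$,
\begin{equation}\label{e.cyclic}
\sum_{\gamma}\frac{4^{-n}}n\varphi(\gamma)=\sum_{\gamma\subseteq\{p\cdot x\le0\}}\frac{4^{-n}}m\varphi(\gamma).
\end{equation}
Taking $\varphi=1$ gives $\sum_nn^{-1}P^n(0,jp^\perp)=\sum_mm^{-1}K^{*m}(j)$. The left side is summable in $j$, so $\sum_jK(j)<1$. Taking Fourier series and using \eqref{e.Shat} gives \eqref{e.symbol}.

Now take $j=0$ and $\varphi=\#(J\ominus F^p)$. For a concatenation of excursions, the top row is the set of their endpoints, up to translation. The right side of \eqref{e.cyclic} is then $\sum_mm^{-1}\tr K_J^m$, which proves \eqref{e.trace}.
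\end{proof}

\subsection{The cost of a row}

Let $J_n=\{1,\dots,n\}$. The following quantities describe a row of $n$ sites and a row with $n$ vacancies:
\[
\ell_p^+(F,n)=n-\#(J_n\ominus F^p),\qquad\ell_p^-(F,n)=\#(J_n-F^p)-n .
\]
Here $J_n-F^p$ is the set of differences. Both quantities lie in $[0,\ell_p(F)]$, vanish at $n=0$, and equal $\ell_p(F)$ for $n\ge\ell_p(F)$. We set $\ell_p^\pm(F,\infty)=\ell_p(F)$.

\begin{lemma}\label{l.rows}
For $0\le n\le\infty$, we have $\int\ell_p^\pm(F,n)\,d\mu=E_p^\pm(n)$.
\end{lemma}

\begin{proof}
Let $n$ be finite. By \eqref{e.symbol}, the operator $I-K$ has symbol $e^{-\|\mu\|}e^{S_p}$. Hence \eqref{e.trace} with $J=J_n$ gives the claim for the sign $+$.

For the other sign, let $J\supseteq J_n$ be finite. By \eqref{e.trace} and Jacobi's identity for complementary minors,
\[
\int\Big(\#(J\ominus F^p)-\#\big((J\setminus J_n)\ominus F^p\big)\Big)d\mu=\log\det\big((I-K_J)^{-1}\big)_{J_n\times J_n}.
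\]
As $J$ increases to $\Z$, the integrand increases to $\#(J_n-F^p)$. By the Neumann series, the matrix on the right tends to $e^{\|\mu\|}T_n(e^{-S_p})$. This gives the claim for the sign $-$.

The strong Szeg\H{o} theorem \cite[Chapter 6]{Simon} says that, for a real continuous $f$ of mean zero, $\log\det T_n(e^f)\to\sum_{j\ge1}j|\hat f(j)|^2$ when this sum is finite. Since $\ell_p(F)\le2r(F)$, the case $n=\infty$ follows by dominated convergence.
\end{proof}

Summing over rational slopes gives the boundary term in every direction.

\begin{lemma}\label{l.sigma}
For every $\nu\in\R^2$, we have $\int s_F(\nu)\,d\mu=\sigma(\nu)$.
\end{lemma}

\begin{proof}
The oriented edges of $\conv F$ are the nonzero vectors $\ell_p(F)p^\perp$. Hence
\[
2s_F(\nu)+2s_F(-\nu)=\sum_p\ell_p(F)\,|p^\perp\cdot\nu| .
\]
The measure $\mu$ is invariant under $F\mapsto-F$. By Lemma \ref{l.rows},
\[
4\int s_F(\nu)\,d\mu=\sum_p\sum_{j\ge1}|jp^\perp\cdot\nu|\,\hat S(jp^\perp)^2=4\sigma(\nu).\qedhere
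\]
\end{proof}

\section{Lattice Points in the Boundary Layer}\label{s.lattice}

\subsection{A uniform bound}

For a bounded measurable set $U$ with area $|U|$, write
\[
\disc U=\#(U\cap\Z^2)-|U| .
\]
Its absolute value is at most the number of unit cells, centered at lattice points, that meet $\partial U$. We first control the boundary of $D\ominus F$, with constants that do not depend on $F$.

\begin{lemma}\label{l.graphs}
If $\Omega$ is admissible, then $N=(\overline D\ominus F)\setminus(D\ominus F)$ contains $\partial(D\ominus F)$ and is covered by at most $C$ rotated graphs of $C$-Lipschitz functions. The constant is independent of $F$, $h$, and $\xi$.
\end{lemma}

\begin{proof}
The first claim holds because $D\ominus F$ is open and $\overline D\ominus F$ is closed. For the second, we may rescale and assume $D=\Omega$. There are finitely many open circular sectors $V_i$, with vertex $0$ and radius $c$, such that for each $z\in\partial\Omega$ some $z+V_i$ misses $\overline\Omega$. If $x\in N$, then $x+k\in\partial\Omega$ for some $k\in F$, so some $x+V_i$ misses $N$. Let $N_i$ be the set of such $x$. No difference of two points of $N_i$ lies in $\pm V_i$. Hence every subset of $N_i$ of diameter less than $c$ lies on a Lipschitz graph, with constant determined by $V_i$. Finally, $N\subseteq\overline\Omega$ is covered by boundedly many sets of that diameter.
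\end{proof}

The next lemma is the main estimate. Although $\partial_FD$ has length of order $h$, its discrepancy is bounded independently of $h$. The reason is that $\partial(D\ominus F)$ is assembled from lattice translates of pieces of $\partial D$, and nearly all of $\partial D$ is used exactly once.

\begin{lemma}\label{l.discrepancy}
If $\Omega$ is admissible, then, for all $h\ge1$, all $\xi$, and all finite $F\subseteq\Z^2$,
\[
|\disc\partial_FD|\le C\,r(F).
\]
\end{lemma}

\begin{proof}
We may assume $r=r(F)\ge1$.

Step 1. We reduce to graphs. Subdivide the boundary arcs, independently of $h$ and $F$, so that each is the graph over a coordinate axis of a convex or concave function with slope at most $2$ in absolute value. Consider one such arc of $\partial D$. After a rotation preserving $\Z^2$, it is $\{(t,f(t)):t_0\le t\le t_1\}$ and $D$ lies below it.

Since all angles lie in $(0,2\pi)$, there is an $M=M(\Omega)\ge 10$ with the following property. For $t\in[t_0+Mr,t_1-Mr]$, the disk of radius $10r$ about $(t,f(t))$ meets no other arc, and in this disk $D$ is the region below the graph. Let $I$ be the union, possibly empty, of the intervals $[j-\frac12,j+\frac12)$ with $j\in\Z$ that lie in $[t_0+Mr,t_1-Mr]$. Put
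\[
V=\{(t,y):t\in I,\ |y-f(t)|<4r\}.
\]

The strips $V$ of different arcs are disjoint. Every point of $\partial_FD$ is within distance $r$ of $\partial D$. So the part of $\partial_FD$ outside the strips lies in boundedly many disks of radius $Cr$, centered at the endpoints of the arcs. By Lemma \ref{l.graphs}, its boundary lies on boundedly many Lipschitz graphs, and its discrepancy is at most $Cr$. It remains to treat one strip.

Step 2. We count by columns. Let
\[
g(t)=\min_{(a,b)\in F}\big(f(t+a)-b\big).
\]
Then $f-3r\le g\le f$ on $I$, and $V\cap\partial_FD=\{(t,y):t\in I,\ g(t)\le y<f(t)\}$. The column over an integer $t$ contains $\lceil f(t)\rceil-\lceil g(t)\rceil$ lattice points. With $u=f-g$, we obtain
\begin{equation}\label{e.columns}
\disc(V\cap\partial_FD)=\Big(\sum_{I\cap\Z}u-\int_Iu\Big)+\sum_{I\cap\Z}\big(\psi(f)-\psi(g)\big).
\end{equation}
Since $f'$ is monotone, $|u'(t)|\le|f'(t+r)-f'(t-r)|$ almost everywhere. The first term of \eqref{e.columns} is therefore bounded in absolute value by $\int_I|u'|\le8r$.

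Step 3. We show that the sawtooth sums cancel. Let $a(t)$ be the least first coordinate of a minimizer in the definition of $g(t)$. Suppose $f$ is convex. For $a<a'$, the difference $f(t+a')-f(t+a)$ is nondecreasing in $t$. Thus, once $(a,b)$ does at least as well as $(a',b')$, it continues to do so as $t$ increases, and $a(t)$ is nonincreasing. In the same way, $a(t)$ is nondecreasing if $f$ is concave. In both cases its total variation is at most $2r$.

Because $F\subseteq\Z^2$, we have $a(t)\in\Z$ and $\psi(g(t))=\psi(f(t+a(t)))$. Define $A$ on integers by $A(t+1)-A(t)=\psi(f(t))$, so that $A$ is $\frac12$-Lipschitz. If $I\cap\Z=\{m,\dots,n\}$, then
\begin{align*}
\sum_{t=m}^n\psi(g(t))={}&A(n+1+a(n))-A(m+a(m))\\
&+\sum_{t=m}^{n-1}\big(A(t+1+a(t))-A(t+1+a(t+1))\big).
\end{align*}
This differs from $A(n+1)-A(m)=\sum_{t=m}^n\psi(f(t))$ by at most $\frac12(r+r+2r)$.
\end{proof}

\subsection{Rational tangents}

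Let $\Omega$ be regular. The normal angle is strictly monotone on each of finitely many arcs. So each direction is the outer normal at no more than $C$ points. For finite $F\subseteq\Z^2$, define
\[
\Psi_F=\sum_z\Big(\pm\ell_p(F)\,\psi(\tau_z)+\ell_p^\pm(F,n_z)-\ell_p(F)\Big),
\]
with the conventions of \eqref{e.Psi}. This is a finite sum, it is $\Z^2$-periodic in $\xi$, and
\begin{equation}\label{e.PsiF}
|\Psi_F|\le C\sum_p\ell_p(F)\le C\,r(F).
\end{equation}

\begin{lemma}\label{l.tangents}
If $\Omega$ is regular and $F\subseteq\Z^2$ is fixed and finite, then $\disc\partial_FD-\Psi_F\to0$ as $h\to\infty$, uniformly in $\xi$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $F$, and $h$ is large. By periodicity we may assume $\xi\in[0,1]^2$.

Step 1. We isolate the exceptional normals. Let $\mathcal C$ be the finite set of $z\in\partial\Omega$ at which $k\cdot\nu(z)$ has more than one maximizer in $F$. These are the points with $\nu(z)=p/|p|$ and $\ell_p(F)>0$. Near such a point use the coordinates $t=p^\perp\cdot x$ and $y=p\cdot x$.

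Choose disjoint open coordinate rectangles $U_z$, centered at the points $z\in\mathcal C$, so small that the following hold near $\overline U_z$. First, $\Omega=\{y<f(t)\}$, where $f$ is strictly monotone on each side of $z$. Second, if $k\in F-F$ and $p\cdot k\ne0$, then along $\partial\Omega$ the product $\nu\cdot k$ has the sign of $p\cdot k$ and is bounded away from zero. Let $U_z'$ be the concentric rectangle of half the size. On $\partial\Omega\setminus\bigcup U_z'$, the maximizer of $k\cdot\nu$ in $F$ beats every other point of $F$ by at least $c$.

Let $Y\subseteq\Z^2$ be finite. If $z\in\mathcal C$ is a tangency of sign $+$, let $n_z(m)$ be the number of points of $Y$ in $hU_z\cap\{y=m\}$. If it has sign $-$, count the points of $\Z^2\setminus Y$ instead. Define
\[
\Gamma(Y)=\sum_z\sum_{m\in\Z}\ell_p^\pm(F,n_z(m)),
\]
where $z$ runs over the tangencies in $\mathcal C$. The functional $\Gamma$ does not depend on $\xi$.

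Call $Y$ \emph{intermediate} if $D\cap\Z^2\subseteq Y\subseteq\overline D\cap\Z^2$. The curvature of $\partial D$ is $O(1/h)$. Hence, for intermediate $Y$ and lines $\{y=m\}$ meeting $hU_z$,
\begin{equation}\label{e.long}
n_z(m)\ge c\sqrt h>\ell_p(F)\quad\mbox{whenever}\quad\pm(\tau_z-m)\ge1 .
\end{equation}

Step 2. We claim that $\#\partial_FY-\Gamma(Y)$ is the same for all intermediate $Y$. Add to $Y$ one new lattice point $x\in\partial D$. Then $\#\partial_FY$ changes by $1-L$, where
\[
L=\#\{k\in F:x-k+F\subseteq Y\cup\{x\}\}.
\]
For $k\in F-F$, the signed distance from $x+k$ to $\partial D$ is $k\cdot\nu(x)+O(1/h)$.

Suppose $x$ lies in none of the sets $hU_z'+\xi$. Then the maximizer of $k\cdot\nu(x)$ is counted in $L$, and no other point is. So $L=1$. If $x\in hU_z$ for a tangency $z$, then $\pm(\tau_z-p\cdot x)\ge ch$ by the strict monotonicity of $f$. By \eqref{e.long}, $\Gamma$ does not change either.

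Suppose instead that $x\in hU'_z+\xi$. The points $x+k$ with $k\in F-F$ all lie in $hU_z$. They belong to $D$ if $p\cdot k<0$, and lie outside $\overline D$ if $p\cdot k>0$. So $L$ is the number of translates of the top row of $F$ that contain $x$ and lie in $Y\cup\{x\}$. Consider the lattice row through $x$ inside $hU_z$. There are three cases.

If $z$ has sign $+$, then $Y$ meets this row in a run of $n\ge0$ consecutive points, which $x$ extends by one. Thus $L=\#(J_{n+1}\ominus F^p)-\#(J_n\ominus F^p)$, and
\[
1-L=\ell_p^+(F,n+1)-\ell_p^+(F,n).
\]
If $z$ has sign $-$, then the points of the row not in $Y$ form a run of length $n\ge1$ with $x$ at one end. Thus $L=\#(J_n-F^p)-\#(J_{n-1}-F^p)$, and
\[
1-L=\ell_p^-(F,n-1)-\ell_p^-(F,n).
\]
If $z$ is not an extremum, then $Y$ contains exactly the points of the row on one side of $x$, and $L=1$. In each case $1-L$ is the change in $\Gamma$, which proves the claim.

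Step 3. We move $\xi$. The set $X$ belonging to any nearby shift is intermediate for $\xi$. By Step 2, $\#\partial_FX-\Gamma(X)$ is locally constant in $\xi$, and hence constant on $[0,1]^2$.

By \eqref{e.long}, a tangency $z$ contributes
\[
\pm\ell_p(F)\lceil\tau_z\rceil+\ell_p^\pm(F,n_z)
\]
to $\Gamma(X)$, up to a term independent of $\xi$. Since $\lceil\tau_z\rceil=\psi(\tau_z)+\tau_z+\frac12$, the difference $\#\partial_FX-\Psi_F$ is an affine function of $\xi\in[0,1]^2$. It is also periodic, so it is constant and equals its mean.

The mean of $\#\partial_FX$ is $|\partial_FD|$. When $\xi$ is uniform, $\tau_z$ is uniform modulo one, so $\psi(\tau_z)$ has mean zero. By the curvature bound, $n_z\ge\ell_p(F)$ unless $\dist(\tau_z,\Z)\le C/h$. So the mean of $\Psi_F$ is $O(1/h)$, and the lemma follows.
\end{proof}

\subsection{Polygons}

When the sides are straight, only the vertices contribute.

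\begin{lemma}\label{l.polygon}
Let $\Omega$ be a polygon and let $F\subseteq\Z^2$ be finite. For all large $h$ and all $\xi$,
\[
\disc\partial_FD=\sum_v\Phi_{W_v,F}(hv+\xi),
\]
where $\Phi_{W,F}$ is $\Z^2$-periodic, depends only on $W$ and $F$, and satisfies $|\Phi_{W,F}|\le Cr(F)$.
\end{lemma}

\begin{proof}
For each direction $\nu$, fix a maximizer $k\in F$ of $k\cdot\nu$. To a positively oriented side $[w,w')$ of $D$ with normal $\nu$, attach the parallelogram
\[
\Pi=\{z-tk:z\in[w,w'),\ 0<t\le1\},
\]
unless $k\cdot\nu=0$, in which case attach nothing. Write $k=\pm jp^\perp$, where $j\ge1$, $p$ is primitive, and $p\cdot(w'-w)>0$. Each line $\{p\cdot x=m\}$ with $m\in\Z\cap[p\cdot w,p\cdot w')$ contains exactly $j$ lattice points of $\Pi$, and $|\Pi|=j\,p\cdot(w'-w)$. Thus
\[
\disc\Pi=j\psi(p\cdot w')-j\psi(p\cdot w).
\]
We assign these two terms to the two endpoints.

Away from the vertices, the parallelograms coincide with the layer. So, for large $h$, the function $1_{\partial_FD}-\sum1_\Pi$ is a sum of terms $\varphi_v(\cdot-hv-\xi)$, where $\varphi_v$ depends only on $W_v$ and $F$ and is supported in a disk of radius $Cr(F)$. By Lemma \ref{l.graphs}, $\varphi_v$ is locally constant off boundedly many Lipschitz graphs. The lattice sum of $\varphi_v(\cdot-hv-\xi)$ minus its integral is therefore $O(r(F))$, and it is a periodic function of $hv+\xi$.
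\end{proof}

\section{Scaling Limit}\label{s.scaling}

\subsection{The area of the boundary layer}

Throughout this section $\Omega$ is admissible. Define
\[
R(F)=\int_{\partial\Omega}s_F(\nu)-|\partial_F\Omega| .
\]
We need an expansion of $R$ that is uniform over all compact sets.

\begin{lemma}\label{l.area}
The function $R$ is continuous in the Hausdorff metric, and
\begin{equation}\label{e.R}
|R(F)|\le Cr(F),\qquad|R(F)-Q(F)|\le Cr(F)^{5/2},
\end{equation}
where
\begin{equation}\label{e.Q}
Q(F)=\chi\,|\conv F|+\sum_vQ_{W_v}(F).
\end{equation}
Here $Q_W$ depends only on $W$ and vanishes for half-planes. The function $Q$, and each term of \eqref{e.Q} separately, is homogeneous of degree two and satisfies
\begin{equation}\label{e.holder}
|Q(F)-Q(F')|\le C\big(r(F)+r(F')\big)^{3/2}d_H(F,F')^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $F_j\to F$, then the indicator of $\Omega\ominus F_j$ converges to that of $\Omega\ominus F$ outside $(\overline\Omega\ominus F)\setminus(\Omega\ominus F)$. This is a null set by Lemma \ref{l.graphs}, so $R$ is continuous. Since $|R(F)|\le C+Cr(F)$, it suffices to prove \eqref{e.R} when $r=r(F)$ is small.

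Step 1. We treat the arcs. Parametrize an arc by length as $z(u)$, with $\nu=(\cos\theta,\sin\theta)$, $z'=\nu^\perp$, and $\theta'=\kappa$. Consider the strip of points $z(u)-t\nu(u)$ with $0<t<2r$ and with $u$ at distance at least $Mr$ from the endpoints. For a large fixed $M$, these strips are embedded and disjoint, and the area element is $(1-\kappa t)\,dt\,du$.

For $k\in F$, the signed distance from $z(u)-t\nu+k$ to $\partial\Omega$ is
\[
-t+k\cdot\nu+\tfrac12\kappa(k\cdot\nu^\perp)^2+O(r^3).
\]
So, up to a set of length $O(r^3)$, the layer over $z(u)$ is given by $0<t\le T(u)$, where
\[
T(u)=\max_{k\in F}\big(k\cdot\nu+\tfrac12\kappa(k\cdot\nu^\perp)^2\big).
\]
Its area in the strip is $\int(T-\frac12\kappa T^2)\,du+O(r^3)$.

Write $s(\theta)=s_F(\nu)$, and let $s'$ be the right derivative. There is a $k_0\in F$ with $k_0\cdot\nu=s$ and $k_0\cdot\nu^\perp=s'$. Let $k_1$ be a maximizer for $T$. Then
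\[
s+\tfrac12\kappa(k_0\cdot\nu^\perp)^2\le T\le s+\tfrac12\kappa(k_1\cdot\nu^\perp)^2,
\]
and $k_i\cdot\nu\ge s-Cr^2$ for $i=0,1$. With $\eta=r^{1/2}$, testing the definition of $s(\theta\pm\eta)$ with $k_i$ gives
\[
s(\theta\pm\eta)\ge s(\theta)\pm\eta\,k_i\cdot\nu^\perp-Cr^2 .
\]
Thus $k_0\cdot\nu^\perp$ and $k_1\cdot\nu^\perp$ lie in a common interval of length
\[
\omega(\theta)=\eta^{-1}\big(s(\theta+\eta)+s(\theta-\eta)-2s(\theta)+2Cr^2\big).
\]
It follows that $|T-s-\frac12\kappa s'^2|\le r|\kappa|\,\omega(\theta)$. We have $\omega\ge0$ and $\int_0^{2\pi}\omega=O(r^{3/2})$. Since $\theta$ is monotone on the arc, $\int|\kappa|\,\omega(\theta)\,du=O(r^{3/2})$. The area of the layer in the strip is therefore
\begin{equation}\label{e.strip}
\int s\,du-\frac12\int(s^2-s'^2)\,\kappa\,du+O(r^{5/2}).
\end{equation}

Step 2. We treat the vertices. The rest of the layer lies within distance $Cr$ of them. Let $W$ be the wedge at a vertex $v$, with normals $\nu_\pm$. Construct the two strips for $W$ as above, and let $A_W$ be the area of the part of $\partial_FW$ outside them. Inside these strips the layer has constant thickness $s_F(\nu_\pm)$. Hence
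\[
\tilde Q_W(F)=Mr\big(s_F(\nu_-)+s_F(\nu_+)\big)-A_W
\]
does not change when $M$ or $r$ is increased. It is homogeneous of degree two, and it vanishes if $W$ is a half-plane.

Within distance $Cr$ of $v$, the sets $\Omega$ and $v+W$ are epigraphs, in the direction of the bisector, of Lipschitz functions that differ by $O(r^2)$. If $U$ is the epigraph of $\varphi$, then $U\ominus F$ is the epigraph of $\max_{(a,b)\in F}(\varphi(\cdot+a)-b)$. So the two layers differ near $v$ by area $O(r^3)$, as do the two pairs of strips. The part of $\partial_F\Omega$ near $v$ and outside the strips thus has area $A_W+O(r^3)$. The same formula for epigraphs shows that
\[
|\tilde Q_W(F)-\tilde Q_W(F')|\le C\big(r(F)+r(F')\big)d_H(F,F').
\]

Step 3. We add the pieces. Extending the integrals in \eqref{e.strip} up to $v$ from both sides adds $Mr(s_F(\nu_-)+s_F(\nu_+))+O(r^3)$. This proves \eqref{e.R} with
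\[
Q(F)=\frac12\int_{\partial\Omega}(s^2-s'^2)\,\kappa\,du+\sum_v\tilde Q_{W_v}(F).
\]
At $v$ the normal angle jumps from some $\theta_v$ to $\theta_v+\pi-\alpha_v$. With these jumps included, the normal winds $\chi$ times around the circle. Also $|\conv F|=\frac12\int_0^{2\pi}(s^2-s'^2)$. So \eqref{e.Q} holds with
\[
Q_{W_v}(F)=\tilde Q_{W_v}(F)-\frac12\int_{\theta_v}^{\theta_v+\pi-\alpha_v}(s^2-s'^2)\,d\theta .
\]
Finally, $s''+s$ is a nonnegative measure of mass at most $2\pi r(F)$, and $|s_F-s_{F'}|\le d_H(F,F')$ on the circle. Integration by parts gives
\[
\int_0^{2\pi}(s_F'-s_{F'}')^2\le C\big(r(F)+r(F')\big)d_H(F,F'),
\]
and \eqref{e.holder} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The zeta function}

The function $R$ also determines the heat trace. Let
\[
\rho(t)=\frac{\E\,R(\sqrt t\beta)}{2\pi t},\qquad \zeta_0=\frac{\E\,Q(\beta)}{2\pi},\qquad \Lambda=\int_0^\infty\big(\rho(t)-\zeta_01_{\{t\le1\}}\big)\frac{dt}t .
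\]
By \eqref{e.R}, we have $\rho(t)=\zeta_0+O(t^{1/4})$ and $\rho(t)=O(t^{-1/2})$, so the integral converges. Write $\gamma_E$ for Euler's constant.

\begin{lemma}\label{l.zeta}
We have $\zeta(0)=\zeta_0$ and $\zeta'(0)=\Lambda+\zeta_0(\gamma_E-\log2)$.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula,
\[
\sum_je^{-\lambda_jt/2}=\frac{\E\,|\Omega\ominus\sqrt t\beta|}{2\pi t}=\frac{|\Omega|}{2\pi t}-\frac b{\sqrt t}+\rho(t)
\]
for a constant $b$. Take the Mellin transform and split it at $t=1$. For each of the two pure powers, the continuation of the integral over $(0,1)$ to $\operatorname{Re}s<\frac12$ is minus the integral over $(1,\infty)$. Hence, for $-\frac14<\operatorname{Re}s<\frac12$,
\[
2^s\,\Gamma(s)\zeta(s)=\frac{\zeta_0}s+\int_0^\infty t^{s-1}\big(\rho(t)-\zeta_01_{\{t\le1\}}\big)\,dt .
\]
Now use $1/\Gamma(s)=s+\gamma_Es^2+O(s^3)$.
\end{proof}

\begin{lemma}\label{l.sum}
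For any random compact sets $F_n\ni0$ that satisfy \eqref{e.coupling},
\[
h^2\sum_{n\ge1}w_n\,\E\,R(F_n/h)=2\zeta(0)\log h+\zeta'(0)-c_\Omega+o(1),
\]
where
\begin{equation}\label{e.cOmega}
c_\Omega=-\zeta_0\log2+\sum_{n\ge1}\Big(\frac{\zeta_0}n-w_n\,\E\,Q(F_n)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.wn}, \eqref{e.coupling}, and \eqref{e.holder}, we have $w_n\E\,Q(F_n)=\zeta_0/n+O(n^{-9/8})$. So the series \eqref{e.cOmega} converges, and
\begin{equation}\label{e.small}
\sum_{n\le h^2}w_n\,\E\,Q(F_n)=2\zeta_0\log h+\zeta_0(\gamma_E-\log2)-c_\Omega+o(1).
\end{equation}
The sum in the lemma, minus the left side of \eqref{e.small}, equals
\[
\int_0^\infty h^4w_n\,\E\big[R(F_n/h)-1_{\{n\le h^2\}}Q(F_n/h)\big]\,dt,\qquad\mbox{where } n=\lceil h^2t\rceil .
\]
By \eqref{e.R} and the bound $\E\,r(F_n)^4\le Cn^2$, the integrand is at most $C\min\{t^{-3/4},t^{-3/2}\}$ in absolute value. For fixed $t$, we have $h^4w_n\to(2\pi t^2)^{-1}$, and $F_n/h\to\sqrt t\beta$ in law with bounded fourth moments. Since $R$ and $Q$ are continuous and grow at most quadratically, the integral tends to $\Lambda$. Conclude using Lemma \ref{l.zeta}.
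\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{t.main}]
Define
\[
\Psi_h(\xi)=\int\disc\partial_FD\,d\mu(F).
\]
By Lemma \ref{l.discrepancy} and \eqref{e.moment}, this is bounded independently of $h$ and $\xi$. It is periodic with mean zero, because the integrand is. By scaling,
\begin{equation}\label{e.split}
\#\partial_FX=h\int_{\partial\Omega}s_F(\nu)-h^2R(F/h)+\disc\partial_FD .
\end{equation}
Insert this in Lemma \ref{l.loops} and apply Lemmas \ref{l.sigma} and \ref{l.sum}. The constant $c_\Omega$ is linear in $Q$, so \eqref{e.Q} splits it as $\chi c_0+\sum_vc(W_v)$. This proves \eqref{e.main}. Taking $\Omega$ to be a disk and using \eqref{e.zetazero}, we find
\begin{equation}\label{e.czero}
c_0=-\frac{\log2}6+\sum_{n\ge1}\Big(\frac1{6n}-w_n\,\E\,|\conv F_n|\Big).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.oscillation}]
Let $\Omega$ be regular. By Lemma \ref{l.tangents}, $\sup_\xi|\disc\partial_FD-\Psi_F|$ tends to zero for each $F$. By Lemma \ref{l.discrepancy} and \eqref{e.PsiF}, it is at most $Cr(F)$. Dominated convergence gives $\Psi_h=\int\Psi_F\,d\mu+o(1)$. By Lemma \ref{l.rows}, this integral is the series in \eqref{e.Psi}, whose terms are bounded by $\frac32E_p$. This proves $(i)$. Part $(ii)$ follows in the same way from Lemma \ref{l.polygon}, with $\Phi_W=\int\Phi_{W,F}\,d\mu$.
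\end{proof}

\begin{remark}\label{r.disk}
Let $\Omega$ be the unit disk and $\xi=0$. Discard the radii $h$ with $\dist(h|p|,\Z)<h^{-1/2}$ for some primitive $p$ with $|p|\le\log h$. They form a set of density zero, and along the remaining radii each $n_z$ tends to infinity. Along those radii,
\begin{multline*}
\log Z(X)=\frac{4G}\pi\,\#X+h\sum_q|q|\,\hat S(q)^2-\frac13\log h\\
-\zeta'(0)+c_0+\sum_{p\text{ primitive}}E_p\,\psi(h|p|)+o(1).
\end{multline*}
Since $\psi(y)=\sum_{j\ge1}\sin(2\pi jy)/(\pi j)$ for $y\notin\Z$, the long-run mean of the last sum against $\sin(2\pi h)$ is $2E_{e_1}/\pi>0$. So the constant term does not converge.
\end{remark}

\section{Other Boundaries}\label{s.other}

\subsection{Free boundary conditions}

Let $B=\{0,1\}^2$. The set $X\ominus B$ indexes the unit squares with all four corners in $X$.

\begin{theorem}\label{t.trees}
Let $\Omega$ be regular and simply connected. The logarithm of the number of spanning trees of the subgraph of $\Z^2$ induced on $X$ is
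\[
\hat S(0)\,\#(X\ominus B)+h\int_{\partial\Omega}\sigma(\nu)-\frac13\log h-\zeta'(0)+c_0-4\sigma(e_1)+\tilde\Psi+o(1).
\]
Here $\tilde\Psi$ is the series in \eqref{e.Psi}, with each nonzero $n_z$ replaced by $n_z\mp1$ when $|p|=1$.
\end{theorem}

\begin{proof}
Let $h$ be large. Near $\partial D$, a step in the coordinate direction closest to $\pm\nu$ changes the signed distance by at least $\frac12$ in that direction. So every lattice point is joined, on its own side of $\partial D$, to points far from $\partial D$. It follows that $X$ and $\Z^2\setminus X$ are connected. Hence the bounded faces of the induced graph are unit squares. By planar duality and the matrix-tree theorem, the graph has $Z(X\ominus B)$ spanning trees.

We have $\#\partial_F(X\ominus B)=\#\partial_{F+B}X-\#\partial_BX$. Apply \eqref{e.split} to both terms and use Lemma \ref{l.loops}. Since $s_{F+B}=s_F+s_B$, the term of order $h$ is unchanged. Lemma \ref{l.sum} applies to the sets $F_n+B$, and $h^2R(B/h)\to Q(B)$. Moreover,
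\[
Q(F+B)-Q(B)=Q(F)+\sum_{|p|=1}s_F(p),
\]
so the constant changes by $-4\sigma(e_1)$.

As before, the discrepancies contribute $\int(\Psi_{F+B}-\Psi_B)\,d\mu+o(1)$. The top row of $F+B$ is $F^p$ if $|p|>1$, and $F^p+\{0,1\}$ if $|p|=1$. In the latter case,
\[
\ell_p^\pm(F+B,n)-\ell_p^\pm(B,n)=\ell_p^\pm(F,n\mp1)\quad\mbox{for }n\ge1 .
\]
Lemma \ref{l.rows} now identifies the integral as $\tilde\Psi$.
\end{proof}

\subsection{Failure for oscillating boundaries}

A smooth curve can touch one lattice line many times, and each contact has a fixed cost.

\begin{proof}[Proof of Theorem \ref{t.failure}]
Let $\mathcal K\subseteq[0,1]$ be the middle-thirds Cantor set. Take a smooth function $f\le0$ on $[-1,2]$ that vanishes exactly on $\mathcal K$. Close up its graph from below to obtain a smooth simply connected domain $\Omega\subseteq\{x_2<0\}$, whose boundary meets the axis in $\mathcal K\times\{0\}$ and meets each vertical line in a finite set. After a vertical dilation by a factor outside a countable set, $\partial\Omega$ has no rational point with $x_2<0$.

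Let $h=3^k$, and let $X$ and $X'$ correspond to $\xi=0$ and $\xi=\eta e_2$ for a sufficiently small $\eta>0$. Then $X'=X\cup(J\times\{0\})$, where $J=\Z\cap3^k\mathcal K$ consists of $2^{k-1}$ separated runs of four consecutive integers.

A translate of $F$ that lies in $X'$ but not in $X$ has its top row in $J\times\{0\}$, and it is determined by the left end of that row. So there are at most $\#J$ such translates, and $\#\partial_FX'\ge\#\partial_FX$. When $F$ is a horizontal edge there are exactly $\#J-2^{k-1}$ of them. The two horizontal loops of length two have total weight $1/16$. By Lemma \ref{l.loops},
\[
\big(\log Z(X')-\hat S(0)\#X'\big)-\big(\log Z(X)-\hat S(0)\#X\big)\ge\frac{2^{k-1}}{16}.\qedhere
\]
\end{proof}

\end{document}
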